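\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{C})}

\begin{document}

\begin{center}
{\large\bf HYPERBOLIC 3-MANIFOLD GROUPS INSIDE\\ THE FREE GROUP FACTOR}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction.}

We show that the fundamental groups of hyperbolic $3$-manifolds of finite volume, whose $L^2$-Betti numbers all vanish, have von Neumann algebras contained in the free group factor.

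\begin{thm}\label{main}
Let $\Gamma$ be a lattice in $\PSL$. Then there is a trace-preserving embedding $L(\Gamma)\hookrightarrow L(\FF_2)$.
\end{thm}

Connes and Shlyakhtenko \cite{CS} introduced $L^2$-homology for von Neumann algebras in the hope that Gaboriau's theory for equivalence relations \cite{Ga1,Ga2} would have an operator algebraic counterpart. The numerical side of this hope did not survive. The continuous version of the first $L^2$-cohomology, defined by Thom \cite{Th}, is always zero \cite{PV}. The free group factors were recently shown to be isomorphic \cite{OA}, and their first $L^2$-Betti number to be infinite \cite{HKSY}.

Gaboriau's theory also has a qualitative side. A subrelation of a treeable relation is treeable, and so it has positive first $L^2$-Betti number unless it is amenable. Hence a nonamenable group with $\beta_1^{(2)}=0$ cannot act freely inside the orbits of a free probability measure preserving action of $\FF_2$. Much evidence pointed to a similar statement for von Neumann algebras. Several standard reasons for the vanishing of $\beta^{(2)}_1(\Gamma)$ prevent $L(\Gamma)$ from embedding into $L(\FF_2)$. This is so for property $T$ \cite{CJ} and for commuting subgroups \cite{Oz}, and both cases are instances of Peterson's $L^2$-rigidity \cite{Pe}. Moreover, if $\Gamma$ is finitely presented and sofic with $\beta_1^{(2)}(\Gamma)=0$, then $L(\Gamma)$ is not isomorphic to $L(\FF_2)$ \cite{Sh2,HJK2}.

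Theorem \ref{main} shows that the statement is false, and that it fails for the most classical $L^2$-acyclic groups. These include the groups of all closed hyperbolic $3$-manifolds and of all hyperbolic knots. In particular $L(\FF_2)$ contains the factor of a word hyperbolic Poincar\'e duality group of dimension three. We have not found such an embedding in the literature for any lattice in $\PSL$. Combined with known results, the theorem shows that these factors are not $L^2$-rigid, have finite nonzero $1$-bounded entropy, and have trivial fundamental group (Section \ref{sub:cons}).

The mechanism is homological, but Betti numbers do not see it. For cocompact $\Gamma$ the module $H_1^{(2)}(\CC\Gamma,\tau)$ of \cite{CS} has dimension zero and is nevertheless nonzero, because $\HH^3$ carries harmonic $1$-forms that fail only logarithmically to be square integrable. We show that every bounded closed $2$-form on $\HH^3$ is, up to an exact form and a small error, the cup product of a fixed Hilbert space valued harmonic form with an almost closed one. We then drive a connection by free Brownian noise built from these two forms. The cup product appears as the It\^o correction, and it makes the curvature decay exponentially in operator norm. In this way connections of small curvature are made flat (Theorem \ref{flatten}). Small curvature is obtained by cutting along sparse walls, and an induction along a hierarchy of Agol and Wise finishes the proof.

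Several ingredients have antecedents. Producing a prescribed quadratic term by small oscillations is the idea of Nash \cite{Na}. Free stochastic differential equations driven by $\ell^2$-cocycles were used by Shlyakhtenko \cite{Sh1}. Flows which move the generators of a free group factor slightly are the tool of \cite{OA} and \cite{Sh3}, though we use no result of those papers. Homotopies along the geodesic flow are standard in $L^p$-cohomology \cite{Pa}, and the boundedness of radial gauges in negative curvature underlies Kazhdan's $\varepsilon$-representations \cite{Ka}. Our argument needs the sphere at infinity to have dimension two. It says nothing about lattices in $SO(n,1)$ for $n\geq4$.

\subsection{Notation.}

We write $\HH$ for hyperbolic $3$-space and $G=\PSL$. The letter $C$ stands for absolute constants, which may change from line to line. For a differential form $\omega$ with values in a Banach space, $\|\omega\|$ is the supremum of the norms of its values on unit vectors. The symbol $d$ is the exterior derivative on $\HH$, and $d_\xi$ is the exterior derivative on $\partial\HH$. Stochastic differentials are written $\dd$.

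Let $(N,\tau)$ be a tracial von Neumann algebra and $K$ a real Hilbert space. For $y=\sum y_j\otimes h_j\in N\otimes K$ with $(h_j)$ orthonormal, put
\[
\|y\|=\max\Big(\big\|\sum y_jy_j^*\big\|,\ \big\|\sum y_j^*y_j\big\|\Big)^{1/2}.
\]
The completion is denoted by $N\otimes_{rc}K$. A bounded operator on $K$ acts on it with the same norm.

Let $\cE$ be the class of countable groups $\Gamma$ for which $L(\Gamma)$ has a trace-preserving embedding into $L(\FF_\infty)$, or equivalently into $L(\FF_2)$. It contains the abelian groups and is closed under subgroups and countable free products. It is also closed under passing to overgroups of finite index. Indeed, $L(\Gamma)\subset M_k(L(\Gamma'))$ when $[\Gamma:\Gamma']=k$, and $M_k(L(\FF_\infty))\cong L(\FF_\infty)$ \cite{VDN}.

\section{A quadratic homotopy formula.}

\subsection{The boundary cocycle.}

Given $x\in\HH$, identify $\partial\HH$ with the unit sphere of $T_x\HH$, and let $\mu_x$ be its rotation invariant probability measure. Let $H$ be the real Hilbert space of square integrable $1$-forms on $\partial\HH$, with $\|\beta\|^2=\int|\beta|^2d\mu_x$. By conformal invariance in dimension two, this norm does not depend on $x$. Thus $G$ acts orthogonally on $H$.

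Define an $H$-valued $1$-form $w$ on $\HH$ by
\[
w_x(X)=d_\xi\langle X,\xi\rangle,\qquad X\in T_x\HH .
\]
It is $G$-equivariant and $\|w\|\le1$. For fixed $\xi$, the form $X\mapsto\langle X,\xi\rangle$ is minus the differential of a Busemann function. Hence $dw=0$.

The derivative of $\mu_x$ in the direction $X$ is $2\langle X,\xi\rangle\mu_x$, and $\langle X,\xi\rangle$ is an eigenfunction of the spherical Laplacian with eigenvalue $2$. So for a smooth function $\varphi$ on $\partial\HH$,
\begin{equation}\label{poisson}
d\int\varphi\,d\mu_x=\langle w,d_\xi\varphi\rangle .
\end{equation}
If $v$ is a $1$-form with values in $N\otimes_{rc}H$, we let $\langle w\wedge v\rangle$ be the $N$-valued $2$-form $(X,X')\mapsto\langle w(X),v(X')\rangle-\langle w(X'),v(X)\rangle$.

\subsection{The formula.}

\begin{prop}\label{homotopy}
For each $R\ge1$ there are $G$-equivariant integral operators $U$ and $V$, with real kernels and finite propagation, with the following properties. If $\omega$ is a smooth $N$-valued $2$-form, then $U\omega$ and $V\omega$ are smooth $1$-forms with values in $N$ and $N\otimes_{rc}H$ respectively, and
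\begin{gather}
\|U\omega\|\le C\|\omega\|,\qquad \|V\omega\|\le CR^{1/2}\|\omega\|,\label{h1}\\
\|dV\omega\|\le C\big(R^{-1/2}\|\omega\|+R^{1/2}\|d\omega\|\big),\label{h2}\\
\|\omega-dU\omega+\langle w\wedge V\omega\rangle\|\le C\big(R^{-1}\|\omega\|+\|d\omega\|\big).\label{h3}
\end{gather}
\end{prop}

\begin{proof}
We first regularize. Let $\Delta$ be the Hodge Laplacian. The operator $Q_0=\int_0^1d^*e^{-t\Delta}dt$ satisfies $dQ_0+Q_0d=1-e^{-\Delta}$. Its kernel is smooth off the diagonal and is $O(\mathrm{dist}^{-2})$ near it. Multiply this kernel by a smooth compactly supported function of the distance, equal to $1$ near $0$, and call the result $Q$.

Then $Q$ is equivariant, has finite propagation, is bounded for the supremum norm and preserves smoothness. The operator $E=1-dQ-Qd$ commutes with $d$ and has a smooth equivariant kernel of finite propagation. In particular $\|E\omega\|_{C^2}\le C\|\omega\|$.

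For $\xi\in\partial\HH$ let $Z_\xi$ be the unit vector field pointing to $\xi$, and let $\Phi_t^\xi$ be its flow. For a form $\omega$ of degree $2$ or $3$ set
\[
\phi_t^\omega(x,\xi)=(\Phi^{\xi*}_tE\omega)_x .
\]
The flow preserves $Z_\xi$ and contracts $Z_\xi^\perp$ by $e^{-t}$. Hence $\|\phi^\omega_t\|\le Ce^{-t}\|\omega\|$.

Fix $x$, and let $k_s$ be the rotations of unit speed about an axis through $x$, with Killing field $K$. Since $k_s\Phi^\xi_t=\Phi_t^{k_s\xi}k_s$, we have
\[
k_s^*\,\phi_t^\omega(x,k_s\xi)=(\Phi_t^{\xi*}k_s^*E\omega)_x .
\]
At distance $t$ from $x$, the field $K$ and its first two covariant derivatives are bounded by $Ce^t$. So the $j$-th Lie derivative of $E\omega$ along $K$ is bounded there by $Ce^{jt}\|\omega\|$, for $j\le2$. It follows that the derivatives of order $j\le 2$ of $\xi\mapsto\phi^\omega_t(x,\xi)$ are bounded by $Ce^{(j-1)t}\|\omega\|$. The same holds for the contraction $i_{Z_\xi}\phi_t^\omega(x,\xi)$, since $Z_\xi(x)=\xi$.

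Let $\varphi_t(\xi)\in N$ be a component of $\phi_t^\omega(x,\xi)$ or of its contraction. Integrating by parts on the sphere, we can put both derivatives on the factor with the smaller index. This gives
\[
\Big\|\int\langle d_\xi\varphi_s,d_\xi\varphi_t^*\rangle\, d\mu_x\Big\|\le Ce^{-|s-t|}\|\omega\|^2 ,
\]
and likewise with the adjoint on the first factor. By Young's inequality, for every real function $m$ on $[0,R]$,
\begin{equation}\label{square}
\Big\|d_\xi\int_0^Rm(t)\varphi_t\,dt\Big\|_{N\otimes_{rc}H}\le C\|m\|_{L^2}\|\omega\| .
\end{equation}

Now define
\[
\alpha^\omega=-\int_0^R\Big(1-\frac tR\Big)\,i_{Z_\xi}\phi^\omega_t\,dt,\qquad
\beta^\omega=\frac1R\int_0^R\phi^\omega_t\,dt .
\]
Then $\|\alpha^\omega\|\le C\|\omega\|$ and $\|\beta^\omega\|\le C\|\omega\|/R$. Cartan's formula and an integration by parts in $t$ give, for every $\xi$,
\begin{equation}\label{cartan}
d\alpha^\omega=E\omega-\beta^\omega-\alpha^{d\omega}.
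\end{equation}
Put
\[
(U\omega)_x=(Q\omega)_x+\int\alpha^\omega(x,\xi)\,d\mu_x(\xi),\qquad V\omega=d_\xi\alpha^\omega .
\]
The bounds \eqref{h1} follow from \eqref{square}. Since $E\omega$ does not depend on $\xi$, equation \eqref{cartan} gives $dV\omega=-d_\xi\beta^\omega-d_\xi\alpha^{d\omega}$. So \eqref{h2} also follows from \eqref{square}. Finally, by \eqref{poisson},
\[
dU\omega=dQ\omega+\int d\alpha^\omega\,d\mu_x+\langle w\wedge V\omega\rangle .
\]
Using \eqref{cartan} and the definition of $E$ we get
\[
\omega-dU\omega+\langle w\wedge V\omega\rangle=Qd\omega+\int(\beta^\omega+\alpha^{d\omega})\,d\mu_x ,
\]
which proves \eqref{h3}.
\end{proof}

\subsection{Passage to the regular representation.}

Let $\cH=L^2(\HH)\otimes H$, a real Hilbert space with the diagonal action of $G$. The next lemma is a form of the amenability of the boundary action.

\begin{lem}\label{iota}
For each $L\geq1$ there are isometries $\iota_x:H\to\cH$, depending smoothly on $x\in\HH$ in operator norm, such that
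\[
\iota_{gx}\,g=g\,\iota_x\quad(g\in G),\qquad \|d\iota\|\le C/L .
\]
The range of $\iota_x$ is supported in the ball of radius $2L+C$ about $x$.
\end{lem}

\begin{proof}
Fix $\psi\in C_c^\infty(1,2)$ and a radial $\chi\in C^\infty_c(\CC)$, both real and of $L^2$-norm one. In the upper half space with $\xi=\infty$, and for $x=(z,a)$, put
\[
\zeta_{x,\xi}(z',a')=L^{-1/2}\,\psi\Big(\frac{\log(a'/a)}L\Big)\,\chi\Big(\frac{z'-z}{a'}\Big).
\]
This formula is invariant under the stabilizer of $\infty$, so it defines $\zeta_{x,\xi}$ equivariantly for all $\xi$. The volume element is $dz'da'/a'^3$. Hence $\|\zeta_{x,\xi}\|_2=1$, $\|a\partial_a\zeta_{x,\xi}\|_2\le C/L$ and $\|a\nabla_z\zeta_{x,\xi}\|_2\le Ce^{-L}$. Set $(\iota_x\beta)(y,\xi)=\zeta_{x,\xi}(y)\beta(\xi)$.
\end{proof}

\section{Flattening of connections.}

\subsection{Graded connections.}

A connection with values in $N$ is a smooth $N$-valued $1$-form $A$ on $\HH$ with $A^*=-A$. Its curvature is $F=dA+A\wedge A$, and $d_A=d+[A\wedge\cdot\,]$. We write $P_{x,y}\in U(N)$ for parallel transport along the geodesic from $y$ to $x$.

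Let $\Gamma\subset G$ be discrete and torsion-free. Let $q:\hat\Gamma\to\Gamma$ be a surjection from a countable group, and put $N=L(\ker q)\subset L(\hat\Gamma)$. A unitary of $L(\hat\Gamma)$ has \emph{degree} $\gamma$ if it is the product of a unitary of $N$ and an element of $q^{-1}(\gamma)$. Such a unitary normalizes $N$. It is orthogonal to $N$ when $\gamma\neq1$.

\begin{defn}
A \emph{graded connection} over $q$ consists of a connection $A$ with values in $N$ and of unitaries $u_\gamma(x)$ of degree $\gamma$, smooth in $x\in\HH$, such that $u_{\gamma\gamma'}(x)=u_\gamma(\gamma'x)u_{\gamma'}(x)$ and
\begin{equation}\label{equiv}
\gamma^*A=u_\gamma Au_\gamma^{-1}-du_\gamma\,u_\gamma^{-1}.
\end{equation}
\end{defn}

\begin{thm}\label{flatten}
There is an absolute constant $\delta_0>0$ with the following property. If there is a graded connection over $q:\hat\Gamma\to\Gamma$ with $\|F\|\le\delta_0$ and $\tau(F)=0$, then $L(\Gamma)$ has a trace-preserving embedding into $L(\hat\Gamma*\FF_\infty)$.
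\end{thm}

The proof occupies the rest of this section.

\subsection{The homotopy formula in the presence of curvature.}

Let $A$ be any connection. The radial gauge at $y$ is
\[
A^y=P_{\cdot,y}^{-1}(dP_{\cdot,y}+AP_{\cdot,y}).
\]
Its curvature is $F^y=P_{y,\cdot}FP_{\cdot,y}$. In polar coordinates $(r,\vartheta)$ about $y$ we have $A^y(\partial_r)=0$ and $\partial_rA^y(\partial_\vartheta)=F^y(\partial_r,\partial_\vartheta)$. Since $\int_0^r\sinh s\,ds\le\sinh r$, this gives
\begin{equation}\label{radial}
\|A^y\|\le\|F\|
\end{equation}
on all of $\HH$. Put $\theta_y=P_{\cdot,y}A^yP_{y,\cdot}$. Then $\|\theta_y\|\le\|F\|$, and for a constant $n\in N$,
\begin{equation}\label{theta}
d_A(P_{\cdot,y}\,n\,P_{y,\cdot})=[\theta_y,\,P_{\cdot,y}\,n\,P_{y,\cdot}].
\end{equation}

\begin{lem}\label{covariant}
Assume that $\|F\|\le2\delta\le1$ and $\tau(F)=0$. Take $R=\delta^{-1/2}$ in Proposition \ref{homotopy}, and set
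\[
b_x=(UF^x)_x,\qquad v_x=(VF^x)_x .
\]
Then $b$ and $v$ are smooth and skew-adjoint, $\tau(b)=0$, $(\tau\otimes1)(v)=0$, and
\begin{gather*}
\|b\|\le C\delta,\qquad\|v\|\le C\delta^{3/4},\qquad\|d_Av\|\le C\delta^{5/4},\\
\|F-d_Ab+\langle w\wedge v\rangle\|\le C\delta^{3/2}.
\end{gather*}
\end{lem}

\begin{proof}
The kernels are real and scalar, so $U$ and $V$ commute with $\tau$, with the adjoint, and with multiplication by constants from $N$. This gives the algebraic assertions. The first two bounds are \eqref{h1}.

Let $T$ be $U$ or $V$. The expression $(TF^x)_x$ depends on $x$ through the point of evaluation and through the center of the gauge. Differentiating in the first variable gives $(dTF^x)_x$. By \eqref{theta}, differentiating covariantly in the second variable, in a unit direction $X$, gives $T$ applied to the form
\[
y\mapsto[\theta_y(X),F^x_y].
\]
This form has norm at most $C\delta^2$. By \eqref{h1}, we conclude that $d_Ab$ differs from $(dUF^x)_x$ by at most $C\delta^2$, and that $d_Av$ differs from $(dVF^x)_x$ by at most $C\delta^{7/4}$.

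The Bianchi identity and \eqref{radial} give $\|dF^x\|=\|[A^x\wedge F^x]\|\le C\delta^2$. Also $F^x_x=F_x$. The last two bounds now follow from \eqref{h2} and \eqref{h3}.
\end{proof}

\subsection{The noise.}

Fix a graded connection $(A,u)$, a point $o\in\HH$ and its Dirichlet domain $D$. Let $\cH_\gamma=L^2(\gamma D)\otimes H$. Then $\cH=\bigoplus_\gamma\cH_\gamma$ and $\cH_\gamma=\gamma\cH_1$.

Let $S_t(h)$, for $h\in\cH_1$ and $t\ge0$, be a free Brownian motion with covariance $\tau(S_s(h)S_t(h'))=\min(s,t)\langle h,h'\rangle$. It generates a copy of $L(\FF_\infty)$, and we work in
\[
L(\hat\Gamma)*L(\FF_\infty)=L(\hat\Gamma*\FF_\infty).
\]
Extend $q$ trivially over $\FF_\infty$. For $h\in\cH_1$ put
\[
S_t(\gamma h)=u_\gamma(o)\,S_t(h)\,u_\gamma(o)^* .
\]
We have $\tau(u_\gamma(o)^*\,n\,u_{\gamma'}(o))=0$ for $n\in N$ and $\gamma\ne\gamma'$. Hence these conjugates are free from each other and from $N$. So $S_t$ extends to a free Brownian motion over $\cH$, free from $N$.

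Let $N_t$ be generated by $N$ and the $S_s$ with $s\le t$. It is normalized by all $u_\gamma(x)$, and it lies in the von Neumann algebra of the kernel of the extended $q$.

We use the free It\^o calculus of \cite{BS}, with the rule $\dd S(h)\,n\,\dd S(h')=\tau(n)\langle h,h'\rangle\,dt$. Consider a stochastic differential
\[
\sum_ja_j\,\dd S(h_j)\,b_j
\]
with $(h_j)$ orthonormal and adapted coefficients. We say that it, and its adjoint, have \emph{size} at most $m$ if $\|\sum a_ja_j^*\|^{1/2}\sup_j\|b_j\|\le m$. Sizes of finite sums are added. Multiplication on either side by an adapted element $n$ multiplies the size by at most $\|n\|$. We prove in Appendix I that
\begin{equation}\label{BG}
\Big\|\int_s^t\dd M\Big\|\le6m\sqrt{t-s}\qquad\text{if $\dd M$ has size at most $m$}.
\end{equation}

For $y=\sum y_j\otimes h_j\in N_t\otimes_{rc}\cH$ we write $y\cdot\dd S=\sum y_j\,\dd S(h_j)$ and $\dd S\cdot y=\sum\dd S(h_j)\,y_j$. Both have size at most $\|y\|$.

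\subsection{Halving the curvature.}

\begin{prop}\label{halve}
There is an absolute constant $\delta_0>0$ such that the following holds for $\delta\le\delta_0$. Let $A_n$ be a connection with values in $N_n$ which satisfies \eqref{equiv}, with $\|F_n\|\le\delta$ and $\tau(F_n)=0$. Then there is a connection $A_{n+1}$ with values in $N_{n+1}$ which satisfies \eqref{equiv}, with
\[
\|F_{n+1}\|\le\delta/2,\qquad\tau(F_{n+1})=0,\qquad\|A_{n+1}-A_n\|\le C\delta^{1/8}.
\]
\end{prop}

\begin{proof}
We may take $n=0$. Put $\sigma=\delta^{1/8}$, and let $\iota$ be given by Lemma \ref{iota} with $L=1/\delta$. Divide $[0,1]$ into intervals $[t_k,t_{k+1}]$ of length at most $\delta^3$. We construct connections $A_t$ with values in $N_t$, one interval at a time. They will satisfy \eqref{equiv}, $\tau(F_t)=0$ and $\|F_t\|\le2\delta$.

\emph{Construction.} Suppose that this has been done for $t\le t_k$. Write $A=A_{t_k}$ and $F=F_{t_k}$. Let $P$ be the parallel transport of $A$, and let $b,v$ be the forms of Lemma \ref{covariant}. For $t\in[t_k,t_{k+1}]$, transport the increments of the noise to $x$ by setting
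\[
S^x_t(h)=P_{x,\gamma o}\,\big(S_t(h)-S_{t_k}(h)\big)\,P_{\gamma o,x},\qquad h\in\cH_\gamma .
\]
This conjugates free families by unitaries from $N_{t_k}$. So for each fixed $x$, the increments of $S^x$ are again those of a free Brownian motion for the filtration $(N_t)$. Define $1$-forms by
\[
W_t=i\,S^x_t(\iota_xw_x),\qquad
Y_t=\frac i2\big(\iota_xv_x\cdot S_t^x-S^x_t\cdot\iota_xv_x\big),
\]
and put
\[
B_t=\sigma W_t+\sigma^{-1}Y_t,\qquad a_t=B_t-(t-t_k)\,b,\qquad A_t=A+a_t .
\]

Only finitely many $\gamma$ contribute near any point, so $a_t$ is smooth. It is skew-adjoint and $\tau(a_t)=0$. Hence $\tau(F_t)=\tau(F)+d\tau(a_t)=0$.

By \eqref{equiv} we have $P_{\gamma x,\gamma y}=u_\gamma(x)P_{x,y}u_\gamma(y)^*$. With the cocycle identity for $u$, this gives
\[
S_t^{\gamma x}(\gamma h)=u_\gamma(x)S^x_t(h)u_\gamma(x)^* .
\]
The objects $U,V,w,\iota$ are $G$-equivariant. It follows that $\gamma^*a_t=u_\gamma a_tu_\gamma^{-1}$, so that $A_t$ satisfies \eqref{equiv}.

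\emph{Sizes.} From now on we fix $x$ and unit tangent vectors at $x$, and measure sizes with respect to $S^x$. By Lemma \ref{covariant}, $\dd W$ has size at most $C$ and $\dd Y$ has size at most $C\delta^{3/4}$.

Let $y=\sum y_j\otimes h_j$ be one of the forms $\iota w$ and $\iota v$, expanded in an orthonormal basis with $h_j\in\cH_{\gamma_j}$. By \eqref{theta}, the covariant derivative of $S^x_t(h_j)$ is $[\theta_{\gamma_jo},S^x_t(h_j)]$, and $\|\theta_{\gamma_j o}\|\le2\delta$. So the stochastic differentials of $d_A(y\cdot S^x_t)$ and $d_A(S^x_t\cdot y)$ have size at most $C(\|d_Ay\|+\delta\|y\|)$. Since $dw=0$ and $\|d\iota\|\le C\delta$, we have
\[
\|d_A(\iota w)\|\le C\delta,\qquad\|d_A(\iota v)\|\le C\delta^{5/4}.
\]
With our choice of $\sigma$, this gives
\begin{equation}\label{sizes}
\text{size}(\dd B)\le C\delta^{1/8},\qquad\text{size}\big(\dd(d_AB)\big)\le C\delta^{9/8}.
\end{equation}
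Now
\begin{equation}\label{Ft}
F_t=F+d_Aa_t+a_t\wedge a_t .
\end{equation}
As $t-t_k\le\delta^3$, we get from \eqref{BG}, \eqref{sizes} and Lemma \ref{covariant} that
\begin{equation}\label{short}
\|a_t\|\le C\delta^{3/2},\qquad\|F_t-F\|\le C\delta^{3/2}.
\end{equation}

\emph{The It\^o correction.} Recall that $\iota_x$ is isometric and that $(\tau\otimes1)(v)=0$. For tangent vectors $X,X'$, the It\^o rule gives
\begin{align*}
\dd W(X)\,\dd W(X')&=-\langle w(X),w(X')\rangle\,dt,\\
\dd W(X)\,\dd Y(X')&=\tfrac12\langle w(X),v(X')\rangle\,dt,\\
\dd Y(X)\,\dd W(X')&=-\tfrac12\langle w(X'),v(X)\rangle\,dt .
\end{align*}
The first expression is symmetric in $X$ and $X'$, so $\dd W\wedge\dd W=0$. The other two give
\[
\dd W\wedge\dd Y+\dd Y\wedge\dd W=\langle w\wedge v\rangle\,dt .
\]
Write $v(X)=\sum v_j\otimes h_j$ and $v(X')=\sum v'_j\otimes h_j$. Then
\[
\dd Y(X)\,\dd Y(X')=\tfrac14\sum_j\big(v_jv_j'+\tau(v_jv'_j)\big)\,dt,
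\]
and this coefficient has norm at most $\|v\|^2\le C\delta^{3/2}$. Therefore
\begin{equation}\label{ito}
\dd B\wedge\dd B=\big(\langle w\wedge v\rangle+O(\delta^{5/4})\big)\,dt .
\end{equation}

\emph{Decay of the curvature.} Apply It\^o's formula to \eqref{Ft}:
\[
\dd F_t=\dd M_t-(d_Ab+b\wedge a_t+a_t\wedge b)\,dt+\dd B\wedge\dd B,
\]
where
\[
\dd M=\dd(d_AB)+\dd B\wedge a_t+a_t\wedge\dd B .
\]
By \eqref{sizes} and \eqref{short}, $\dd M$ has size at most $C\delta^{9/8}$. By \eqref{ito}, \eqref{short} and the last estimate of Lemma \ref{covariant},
\[
\dd F_t=-F_t\,dt+\dd M_t+O(\delta^{5/4})\,dt .
\]
This holds on every interval constructed so far. We multiply by $e^t$ and integrate from $0$. Applying \eqref{BG} to the Brownian motion obtained by concatenating the $S^x$, we get
\[
\|F_t\|\le e^{-t}\delta+C\delta^{9/8},\qquad t\le t_{k+1},
\]
with $C$ independent of $k$. If $\delta_0$ is small enough, the right side is at most $2\delta$, so the construction continues. At $t=1$ it is at most $\delta/2$.

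Finally, $\|A_1-A_0\|\le C\delta^{1/8}$ by \eqref{BG}, \eqref{sizes} and the bound on $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flatten}]
Apply Proposition \ref{halve} repeatedly, with $\delta=2^{-n}\delta_0$ at the $n$-th step. The differences $A_n-A_0$ converge uniformly. Let $A_\infty$ be the limit of the $A_n$. It is continuous and satisfies \eqref{equiv}.

Let $g_n(x)$ be the parallel transport of $A_n$ from $o$ to $x$. The $g_n$ converge locally uniformly to a unitary valued function $g$. By \eqref{radial}, $\|dg_n+A_ng_n\|\le2^{-n}\delta_0$. Hence $g$ is of class $C^1$ and $dg=-A_\infty g$.

By \eqref{equiv}, the functions $x\mapsto g(\gamma x)$ and $x\mapsto u_\gamma(x)g(x)$ solve the same linear differential equation. Therefore
\[
\pi(\gamma)=g(\gamma x)^*\,u_\gamma(x)\,g(x)
\]
does not depend on $x$. The cocycle identity shows that $\pi$ is a unitary representation of $\Gamma$. The function $g$ takes values in the von Neumann algebra of the kernel of the extended $q$. So $\pi(\gamma)$ has degree $\gamma$, and $\tau(\pi(\gamma))=0$ for $\gamma\ne1$. Thus $\pi$ extends to a trace-preserving embedding of $L(\Gamma)$.
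\end{proof}

\section{Gluing along sparse walls.}

We now produce graded connections of small curvature. Fix a torsion-free lattice $\Lambda\subset G$. Fix also a smooth triangulation of $\Lambda\backslash\HH$ with an ordering of its vertices, and lift it to $\HH$. The vertices of each simplex are then ordered invariantly, and they lie in distinct $\Lambda$-orbits. A subset of $\HH$ is called \emph{$\Theta$-cocompact} if it is contained in the $\Theta$-orbit of a compact set.

\begin{prop}\label{glue}
For every $\Lambda$-cocompact set $Z\subset\HH$ there is a number $r$ with the following property. Let $\Gamma\subset\Lambda$ act without inversions on a countable tree $\cT$. Let $\Omega$ be the open $1$-neighborhood of a nonempty closed convex $\Gamma$-invariant set $\Omega_0$, and let $f:\Omega\to\cT$ be continuous and equivariant. Suppose that each edge $e$ is assigned a nonempty closed convex set $K_e\subset\HH$, so that:
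\begin{enumerate}
\item[(a)] $K_{\gamma e}=\gamma K_e$ and $\partial K_e\subset Z$;
\item[(b)] $K_e$ contains the preimage under $f$ of the interior of $e$;
\item[(c)] $\mathrm{dist}(K_e,K_{e'})\ge2r+10$ for $e\ne e'$.
\end{enumerate}
If all vertex stabilizers belong to $\cE$, then $\Gamma\in\cE$.
\end{prop}

\begin{proof}
\emph{The group $\hat\Gamma$.} Orient the edges invariantly, and write $e^-,e^+$ for the endpoints of $e$. Let $\hat\Gamma_0$ be the free product of one vertex stabilizer for each orbit of vertices, and of a copy of $\FF_\infty$. Let $q:\hat\Gamma_0\to\Gamma$ be a surjection which is the inclusion on these stabilizers.

For each vertex $\nu$, in the orbit of a representative $\nu_0$, choose $t_\nu\in\hat\Gamma_0$ with $q(t_\nu)\nu_0=\nu$. Put
\[
c(\gamma,\nu)=t_{\gamma\nu}\,\big[q(t_{\gamma\nu})^{-1}\gamma\,q(t_\nu)\big]\,t_\nu^{-1}\in\hat\Gamma_0 ,
\]
where the bracket is read in the free factor $\Gamma_{\nu_0}$. Then
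\[
q(c(\gamma,\nu))=\gamma,\qquad c(\gamma\gamma',\nu)=c(\gamma,\gamma'\nu)\,c(\gamma',\nu).
\]

The group $\Gamma$ acts freely on the pairs $(e,a)$, where $e$ is an edge of $\cT$ and $a$ is a vertex of the triangulation. Let $\hat\Gamma$ be obtained from $\hat\Gamma_0$ by adjoining a free generator $z_{e,a}$ for one pair in each orbit, and set $q(z_{e,a})=1$. Define $z_{e,a}\in\ker q$ for all pairs by the rule
\[
z_{\gamma e,\gamma a}=c(\gamma,e^+)\,z_{e,a}\,c(\gamma,e^-)^{-1}.
\]
By hypothesis $\hat\Gamma*\FF_\infty\in\cE$. By Theorem \ref{flatten}, it suffices to find a graded connection over $q$ with $\|F\|\le\delta_0$ and $\tau(F)=0$. Let $N=L(\ker q)$.

\emph{Transition functions.} Let $a_0,\dots,a_k$ be the vertices of a simplex. The elements $z_{e,a_0},\dots,z_{e,a_k}$ are obtained from distinct new generators by multiplying on both sides by elements of $\hat\Gamma_0$. So they freely generate a free group. Substituting them in the maps of Lemma \ref{interp} (Appendix II), we obtain norm continuous maps $g_e:\HH\to U(N)$ such that
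\begin{equation}\label{geq}
g_{\gamma e}(\gamma x)=c(\gamma,e^+)\,g_e(x)\,c(\gamma,e^-)^{-1}.
\end{equation}
The winding number of $g_e$ along each edge of the triangulation is zero. The same four maps are used on all simplices. Hence the $g_e$ have a modulus of continuity on $Z$ which depends only on $Z$ and the triangulation.

Let $\rho_e=\mathrm{dist}(\cdot,K_e)$, and let $p_e$ be the nearest point projection onto $K_e$. At distance $\rho$ from $K_e$, this projection contracts lengths by a factor at least $\cosh\rho$. Given $\varepsilon>0$, we can therefore choose $r$, independently of $\Gamma$, such that $g_e\circ p_e$ oscillates by at most $\varepsilon$ on every unit ball centered in $\{\rho_e>r\}$.

Fix a smooth radial probability density supported in the unit ball. Average $g_e\circ p_e$ against it and take the unitary part. For small $\varepsilon$ this defines smooth maps
\[
k_e:\{\rho_e>r\}\to U(N).
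\]
They satisfy \eqref{geq}, they are within $C\varepsilon$ of $g_e\circ p_e$, and $\|dk_e\|\le C\varepsilon$.

Let $\vartheta_e(x)$ be the winding number of the following path of unitaries. First follow $g_e$ from a vertex of the triangulation to $p_e(x)$, and then take the short arc from $g_e(p_e(x))$ to $k_e(x)$. This number does not depend on the choices, because $\HH$ is simply connected and edges have winding number zero. We have $\vartheta_{\gamma e}(\gamma x)=\vartheta_e(x)$ and $i\,d\vartheta_e=\tau(k_e^{-1}dk_e)$. Replacing $k_e$ by $e^{-i\vartheta_e}k_e$, we keep \eqref{geq} and obtain
\begin{equation}\label{ke}
\|dk_e\|\le C\varepsilon,\qquad\tau(k_e^{-1}dk_e)=0 .
\end{equation}

\emph{Moving the walls outward.} Let $\chi_e$ be the average of the indicator function of $\{\rho_e>r+2\}$ against the same density. It vanishes where $\rho_e\le r+1$, it equals $1$ where $\rho_e\ge r+3$, and $\|d\chi_e\|\le C$.

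The sets $\Omega_e=\Omega\cap\{\rho_e<r+4\}$ are convex, and by (c) they are at distance at least $2$ from each other. By (b), $f(\Omega_e)$ meets the interior of no edge other than $e$. So it is either contained in the closed edge $e$, or it is a single vertex.

In the first case, identify $e$ with $[0,1]$, with $e^-=0$, and put $f'=\chi_ef$ on $\Omega_e$. Put $f'=f$ everywhere else. Note that $f$ is locally constant outside the sets $K_e$. Hence $f':\Omega\to\cT$ is continuous and equivariant. Near each point it is either constant, or a smooth map into a closed edge $e$ with $\|df'\|\le C$. In the latter case $\rho_e>r$ near that point.

\emph{The connection.} For a vertex $\nu$, let $O_\nu$ be the preimage under $f'$ of the open star of $\nu$. These sets cover $\Omega$, and no three of them meet. Two of them meet only if they are of the form $O_{e^-}$ and $O_{e^+}$, and then $k_e$ is defined on the intersection.

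Glue the trivial bundles $O_\nu\times L(\hat\Gamma)$ by identifying $(x,n)$ over $O_{e^-}$ with $(x,k_e(x)n)$ over $O_{e^+}$. By \eqref{geq}, the formula
\[
\gamma\cdot(x,n)_\nu=(\gamma x,\ c(\gamma,\nu)\,n)_{\gamma\nu}
\]
defines an action of $\Gamma$ on the resulting bundle.

Define a connection form $A_\nu$ on $O_\nu$ as follows. It is zero where $f'=\nu$. Where $f'=s$ lies in the interior of the edge $e=[0,1]$, put
\[
A_{e^-}=s\,k_e^{-1}dk_e,\qquad A_{e^+}=-(1-s)\,dk_e\,k_e^{-1}.
\]
These forms are smooth, and $A_{e^+}=k_eA_{e^-}k_e^{-1}-dk_e\,k_e^{-1}$. So they define a $\Gamma$-invariant connection. Its curvature is zero outside the overlaps. On an overlap it is
\[
ds\wedge k_e^{-1}dk_e-s(1-s)\,k_e^{-1}dk_e\wedge k_e^{-1}dk_e .
\]
By \eqref{ke}, the curvature has trace zero and norm at most $C\varepsilon$.

It remains to pass from $\Omega$ to $\HH$. In the hyperboloid model, average the nearest point projection onto $\Omega_0$ against our radial density, and rescale the result to lie on the hyperboloid. This gives a smooth $\Gamma$-equivariant map $\HH\to\Omega_0\subset\Omega$ whose derivative is bounded by $C$. Pull back the bundle and the connection by this map, and trivialize by parallel transport from one point.

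All transition functions and connection forms take values in $N$, and $c(\gamma,\nu)$ has degree $\gamma$. So in this trivialization $\gamma$ acts by unitaries $u_\gamma(x)$ of degree $\gamma$. We have obtained a graded connection with $\tau(F)=0$ and $\|F\|\le C\varepsilon$. We choose $\varepsilon$ so that $C\varepsilon\le\delta_0$.
\end{proof}

\section{Lattices in $\PSL$.}

\subsection{Hierarchies.}

Let $\Lambda\subset G$ be a torsion-free lattice. Call a subgroup $\Theta\subset\Lambda$ \emph{admissible} if it is geometrically finite and contains every maximal parabolic subgroup of $\Lambda$ that it meets nontrivially. If $\Lambda$ is cocompact, this just means that $\Theta$ is quasiconvex, and the horoballs below are absent.

An admissible subgroup has a \emph{core}. By this we mean a nonempty closed convex $\Theta$-invariant set $K$ which is the union of a $\Theta$-cocompact set and of finitely many $\Theta$-orbits of horoballs, whose stabilizers are maximal parabolic subgroups of $\Lambda$ contained in $\Theta$. One can take the convex hull of the limit set, unless $\Theta$ is trivial or parabolic, in which case one takes a point or a horoball. Closed metric neighborhoods of a core are cores, and $\partial K$ is $\Theta$-cocompact.

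We use the following result of $3$-manifold topology.

\begin{thm}[Agol, Wise, Einstein]\label{hier}
Every lattice in $G$ has a torsion-free subgroup $\Lambda$ of finite index with the following properties.
\begin{enumerate}
\item[(i)] Every finitely generated subgroup of $\Lambda$ is an intersection of subgroups of finite index.
\item[(ii)] $\Lambda$ has a finite hierarchy by admissible subgroups. That is, $\Lambda$ is the fundamental group of a finite graph of groups with admissible edge and vertex groups, so is each vertex group, and so on, until after finitely many steps only abelian groups remain.
\end{enumerate}
\end{thm}

Lattices in $G$ are virtually compact special and satisfy (i) by \cite{Ag,Wi}. In the cocompact case, (ii) is Wise's quasiconvex hierarchy \cite{Wi}.

In the presence of cusps, \cite[Theorem 1]{Ei} gives a hierarchy which terminates in the peripheral groups. Its edge groups are undistorted, and they contain each maximal parabolic subgroup that they meet nontrivially. This implies (ii), as follows. Undistorted edge groups force the vertex groups to be undistorted, and undistorted subgroups are geometrically finite \cite{Hr}. A maximal parabolic subgroup $P\cong\mathbb Z^2$ of a group in the hierarchy fixes a vertex of the Bass--Serre tree, because each edge stabilizer in $P$ is trivial or all of $P$. If a nontrivial element of $P$ fixes another vertex, then it fixes the segment between them, and so does $P$. Thus the vertex groups are admissible too.

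\begin{lem}\label{sep}
Let $K$ be a core of an admissible subgroup $\Theta\subset\Lambda$, and let $\ell>0$. There is a normal subgroup $\Lambda'\subset\Lambda$ of finite index such that $\mathrm{dist}(K,\gamma K)>\ell$ for all $\gamma\in\Lambda'\setminus\Theta$.
\end{lem}

\begin{proof}
Replacing $K$ by its closed $\ell$-neighborhood, we need only arrange that $\gamma K\cap K=\emptyset$. Choose a $\Lambda$-invariant family of disjoint open horoballs at the parabolic points. Take them so deep that each one meeting $K$ is contained in $K$ and has its stabilizer in $\Theta$. Let $\HH_0$ be their complement.

Then $K\cap\HH_0$ is $\Theta$-cocompact. If $\gamma K$ meets $K$, then it does so in $\HH_0$. So the elements $\gamma\in\Lambda$ with $\gamma K\cap K\ne\emptyset$ form finitely many double cosets of $\Theta$. By Theorem \ref{hier}(i), some subgroup of finite index contains $\Theta$ and misses the other double cosets. Let $\Lambda'$ be the intersection of its conjugates.
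\end{proof}

\subsection{Proof of Theorem \ref{main}.}

Let $\Lambda$ be as in Theorem \ref{hier}. It suffices to show that $\Lambda\in\cE$, and we argue by induction up the hierarchy. So let $\Gamma\subset\Lambda$ be admissible and act on a Bass--Serre tree $\cT$ with finitely many orbits of edges. Assume that the edge groups are admissible and that the vertex groups are in $\cE$. We must show that $\Gamma\in\cE$.

Let $\Omega_0$ be a core of $\Gamma$, and let $\Omega$ be its open $1$-neighborhood. As noted above, each maximal parabolic subgroup $P\subset\Gamma$ fixes a vertex of $\cT$. Map the vertices of the triangulation of $\HH$ equivariantly to vertices of $\cT$. Do this so that, for each such $P$, all vertices in a deep horoball stabilized by $P$ go to one fixed vertex of $P$. Extend over the ordered simplices by geodesic coning. We obtain a continuous equivariant map $f:\Omega\to\cT$.

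The map $f$ is nonconstant on only finitely many $\Gamma$-orbits of simplices, and it sends each simplex into a finite subtree. Hence the preimage of the interior of an edge $e$ is $\Gamma_e$-cocompact. It is therefore contained in some core $K_e$ of $\Gamma_e$, and we choose these cores equivariantly. The set $Z=\bigcup_e\partial K_e$ is $\Lambda$-cocompact. Let $r$ be the number which Proposition \ref{glue} assigns to $Z$.

By Lemma \ref{sep}, there is a normal subgroup $\Gamma'\subset\Gamma$ of finite index such that
\begin{equation}\label{far}
\mathrm{dist}(K_e,K_{e'})\ge2r+10
\end{equation}
whenever $e\neq e'$ lie in the same $\Gamma'$-orbit. Let $E_1,\dots,E_m$ be the $\Gamma'$-orbits of edges. Let $\cT_j$ be the forest formed by all vertices and by the edges in $E_1\cup\dots\cup E_j$. We claim that the stabilizer in $\Gamma'$ of each component of $\cT_j$ belongs to $\cE$.

For $j=0$, these stabilizers are subgroups of vertex groups. Let $j\geq1$, and let $\mathcal C$ be a component of $\cT_j$, with stabilizer $\Gamma''$. Collapse to a point each component of $\cT_{j-1}$ inside $\mathcal C$. We obtain a tree $\bar{\mathcal C}$ on which $\Gamma''$ acts. Its edges lie in $E_j$, and its vertex stabilizers are in $\cE$ by induction on $j$.

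Compose $f$ with the nearest point retraction $\cT\to\mathcal C$ and with the collapse. This gives a $\Gamma''$-equivariant map $\Omega\to\bar{\mathcal C}$, under which the interior of each edge has the same preimage as under $f$. By \eqref{far}, Proposition \ref{glue} applies, and $\Gamma''\in\cE$. This proves the claim.

For $j=m$ we get $\Gamma'\in\cE$, and hence $\Gamma\in\cE$. \qed

\subsection{Some consequences for $L^2$-invariants and free entropy.}\label{sub:cons}

Let $h$ denote the $1$-bounded entropy of Hayes \cite{Ha1}. It is an invariant of the tracial von Neumann algebra. For a II$_1$ factor it obeys the compression formula of \cite{CS}, namely $h(pMp)=\tau(p)^{-2}h(M)$ \cite{HJK1}. The existence of an algebra with $0<h<\infty$ was raised as a problem in \cite{HJK1}.

\begin{cor}
Let $\Gamma$ be a torsion-free lattice in $\PSL$, and let $M=L(\Gamma)$. Then $M$ is a nonamenable subfactor of $L(\FF_2)$ with the following properties.
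\begin{enumerate}
\item[(a)] $\beta^{(2)}_k(\CC\Gamma,\tau)=0$ for all $k$, but $M$ is not $L^2$-rigid.
\item[(b)] $0<h(M)<\infty$.
\item[(c)] $M$ has trivial fundamental group, and it is not an interpolated free group factor.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The $L^2$-Betti numbers of $\Gamma$ vanish \cite{Lu}, and they are those of $\CC\Gamma$ \cite{CS}. The algebra $L(\FF_2)$ has a closable derivation into a multiple of the coarse bimodule whose resolvents are compact \cite{Pe}. A compact operator sends a weakly null sequence of unitaries of $M$ to $0$ in $\|\cdot\|_2$. So the resolvents do not converge to the identity uniformly on the unit ball of $M$, and $M$ is not $L^2$-rigid.

(b) The group $\Gamma$ is finitely presented and residually finite, with $\beta^{(2)}_1(\Gamma)=0$. Hence $h(M)<\infty$ by \cite{Sh2,HJK2}. By the solution of the Peterson--Thom conjecture \cite{Ha2,BC,BoC}, every nonamenable subalgebra of $L(\FF_2)$ has positive $1$-bounded entropy in the presence of $L(\FF_2)$. Thus $h(M)\ge h(M:L(\FF_2))>0$.

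(c) The first assertion follows from (b) and the compression formula. The second holds because interpolated free group factors have $h=\infty$ \cite{HJK1}.
\end{proof}

\begin{cor}
Let $\Gamma$ be the fundamental group of a closed $3$-manifold modeled on one of the eight geometries. Then $L(\Gamma)$ embeds into $L(\FF_2)$ if and only if the geometry is neither $\HH^2\times\mathbb R$ nor $\widetilde{SL_2}(\mathbb R)$.
\end{cor}

\begin{proof}
In these two cases $\Gamma$ contains $\FF_2\times\mathbb Z$, so the solidity of $L(\FF_2)$ \cite{Oz} rules out an embedding. The hyperbolic case is Theorem \ref{main}. In the other five cases $\Gamma$ is amenable.
\end{proof}

\section{Appendix I: A free martingale inequality.}

We prove \eqref{BG}. The argument is that of Biane and Speicher \cite{BS}, adapted to several Brownian motions and to our notion of size. In Section 3 the coefficients are piecewise norm continuous, and the rows $(a_j)$ are norm limits of finite rows. So it is enough to treat finite sums, and the general case follows from the inequality itself.

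Let $z,z'\geq0$ be adapted. If $\dd M=\sum a_j\,\dd S(h_j)\,b_j$ has size at most $m$, then
\[
\tau(z\,\dd M\,z'\,\dd M^*)=\sum_j\tau(za_ja_j^*)\,\tau(b_jz'b_j^*)\,dt\le m^2\tau(z)\tau(z')\,dt .
\]
By traciality the same bound holds for $\dd M^*$. The left side is a positive semidefinite form in $\dd M$. So by the triangle inequality the bound holds for all differentials of size at most $m$.

Let $X$ be the real or imaginary part of $\int_s\dd M$. Splitting self-adjoint $z,z'$ into positive and negative parts, we get
\[
|\tau(z\,\dd X\,z'\,\dd X)|\le m^2\,\tau(|z|)\,\tau(|z'|)\,dt .
\]
Put $\kappa_j=\tau(|X|^j)$. For odd $i,j$ we have $2\kappa_i\kappa_j\le\kappa_{i-1}\kappa_{j+1}+\kappa_{i+1}\kappa_{j-1}$, by the Cauchy--Schwarz inequality. It\^o's formula therefore gives
\[
\frac{d\kappa_{2n}}{dt}\le m^2n\sum_{i+j=2n-2}\kappa_i\kappa_j\le2m^2n\sum_{i+j=n-1}\kappa_{2i}\kappa_{2j}.
\]
The even moments of a semicircular variable of variance $2m^2(t-s)$ satisfy this relation with equality. By induction on $n$, they dominate the $\kappa_{2n}$. Hence $\|X_t\|\le2\sqrt2\,m\sqrt{t-s}$. Adding the real and imaginary parts gives \eqref{BG}.

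\section{Appendix II: Interpolation of free unitaries.}

The \emph{winding number} of a smooth path $u$ of unitaries is $\frac1i\int\tau(u^{-1}du)$. It extends to norm continuous paths. It is additive, invariant under homotopy with fixed endpoints, and unchanged when the path is multiplied by constant unitaries.

We use two facts about the unitary group of a II$_1$ factor, with the norm topology. A loop is null-homotopic if and only if its winding number is zero \cite{ASS}. The second homotopy group vanishes \cite{Sc}.

\begin{lem}\label{interp}
Let $z_0,\dots,z_3$ be free Haar unitaries. For $0\le k\le3$ there are norm continuous unitary valued maps $\phi_k(z_0,\dots,z_k)$ on the standard $k$-simplex with the following properties.
\begin{enumerate}
\item[(i)] $\phi_0(z_0)=z_0$, and the restriction of $\phi_k$ to the $j$-th face is $\phi_{k-1}(z_0,\dots,\widehat{z_j},\dots,z_k)$.
\item[(ii)] $z_0^{-1}\phi_k$ takes values in the von Neumann algebra generated by $z_0^{-1}z_1,\dots,z_0^{-1}z_k$.
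\item[(iii)] The path $\phi_1$ has winding number zero.
\end{enumerate}
\end{lem}

Here $\phi_k$ is evaluated on any free Haar tuple by means of the isomorphism that matches the generators. Property (ii) implies that
\[
\phi_k(cz_0c',\dots,cz_kc')=c\,\phi_k(z_0,\dots,z_k)\,c'
\]
whenever $c,c'$ are unitaries and both tuples are free Haar tuples. This is what gives \eqref{geq}.

\begin{proof}
Put $\phi_1(s)=z_0\exp\big(s\log(z_0^{-1}z_1)\big)$, using the principal branch. The logarithm of a Haar unitary has trace zero, which gives (iii).

For $k=2,3$, condition (i) prescribes $z_0^{-1}\phi_k$ on the boundary of the simplex. By (ii) for $k-1$, these boundary values lie in the unitary group of
\[
W^*(z_0^{-1}z_1,\dots,z_0^{-1}z_k)\cong L(\FF_k),
\]
which is a II$_1$ factor. For $k=2$ they form a loop of winding number zero, and for $k=3$ they form a $2$-sphere. In both cases they extend continuously over the simplex.
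\end{proof}

\end{document}
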